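\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Exa}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Automorphism groups of CR manifolds]{Automorphism groups of real-analytic CR manifolds with finite-dimensional symmetry algebras}
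\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V40, 32H02, 32V25, 22E15}
\keywords{Global CR automorphism group, stability group, Lie group structure, nonminimal point, compact-open topology}

\begin{abstract}
We show that the group of real-analytic CR automorphisms of a connected real-analytic CR manifold $M$ is a Lie group in the compact-open $\cC^\omega$ topology whenever the local algebras of infinitesimal automorphisms of $M$ are finite-dimensional. This covers every holomorphically nondegenerate $M$ that is minimal at one point, with no compactness assumption. All stability groups of such an $M$ are Lie groups as well. If $M$ is holomorphically nondegenerate and everywhere minimal, we also show that the $\cC^0$ and $\cC^\omega$ topologies on the automorphism group coincide.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

By a theorem of H.~Cartan \cite{Ca}, the automorphisms of a bounded domain in $\C^N$ form a Lie group for the topology of locally uniform convergence. The corresponding problem for the group $\Aut_\CR(M)$ of real-analytic CR automorphisms of a real-analytic CR manifold $M$ was studied in \cite{BRWZ,LMZ,DJL}. The infinitesimal problem is much better understood. Let $\hol(M,p)$ be the Lie algebra of germs at $p$ of real-analytic vector fields on $M$ whose flows are CR. Baouendi, Ebenfelt and Rothschild \cite[Theorem~2]{BER98} proved that if $M$ is connected, holomorphically nondegenerate and minimal at some point, then
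\begin{equation}\label{e:F}
\dim\hol(M,p)<\infty\quad\text{for every }p\in M.
\end{equation}
(We follow the terminology of \cite{BERbook}.) This suggests the following question:

{\em Does condition \eqref{e:F} alone make $\Aut_\CR(M)$ a Lie group in its natural topology?}

We use the compact-open $\cC^r$ topologies of \cite{BRWZ,LMZ}, which are defined in charts, for the maps and their inverses. For $0\le r\le\infty$ one takes uniform convergence on compact sets of the derivatives of order at most $r$. For $r=\omega$ one takes, over each compact set, the inductive limit of the spaces of holomorphic maps on its complex neighbourhoods. By \cite{Ma}, it is equivalent to form the inductive limit over open sets, as in \cite{LMZ}.

We answer the question affirmatively. For hypersurfaces the result reads as follows.

\begin{Cor}\label{c:hyp}
Let $M$ be a connected holomorphically nondegenerate real-analytic hypersurface in a complex manifold of dimension at least two. Then $\Aut_\CR(M)$ is a Lie group in the compact-open $\cC^\omega$ topology and acts real-analytically on $M$. In a complex surface, this holds for every connected real-analytic hypersurface that is not Levi-flat.
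\end{Cor}

Our main theorem applies in any codimension.

\begin{Thm}\label{t:main}
Let $M$ be a real-analytic CR manifold with finitely many connected components.
\begin{enumerate}
\item[(i)] Assume \eqref{e:F}, as is the case when each component of $M$ is holomorphically nondegenerate and minimal at some point. Then $\Aut_\CR(M)$ is a Lie group in the compact-open $\cC^\omega$ topology and acts real-analytically on $M$. Its Lie algebra consists of the complete real-analytic infinitesimal CR automorphisms of $M$.
\item[(ii)] Assume that $M$ is holomorphically nondegenerate and minimal at every point. Then the compact-open $\cC^r$ topologies on $\Aut_\CR(M)$ coincide for all $r=0,1,2,\dots,\infty,\omega$. Moreover, $\Aut_\CR(M)$ is closed in the group of homeomorphisms of $M$.
\end{enumerate}
\end{Thm}

The proof also gives a result on the stability group $\Aut(M,p)$, the group of germs of real-analytic CR diffeomorphisms $(M,p)\to(M,p)$.

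\begin{Thm}\label{t:stab}
If $M$ satisfies \eqref{e:F}, then for every $p\in M$ the group $\Aut(M,p)$ is a Lie group in its inductive limit topology. Its Lie algebra is $\hol_0(M,p):=\{Y\in\hol(M,p):Y(p)=0\}$.
\end{Thm}

Let us compare these statements with earlier work. Baouendi, Rothschild, Winkelmann and Zaitsev \cite{BRWZ} obtained the Lie group structure on $\Aut_\CR(M)$ when $M$ is minimal and finitely nondegenerate everywhere. Lamel, Mir and Zaitsev \cite[Theorem~1.2]{LMZ} allowed a {\em compact} set $K$ on which $M$ is only essentially finite. They also showed that the $\cC^r$ topologies agree for $r\ge k$, with $k$ depending on $M$. Della Sala, Juhlin and Lamel \cite{DJL} extended the underlying parametrization theorem to minimal holomorphically nondegenerate manifolds and derived a Lie group criterion from it. Combined with \cite[Theorem~2.2]{LMZ}, their parametrization replaces essential finiteness on $K$ by holomorphic nondegeneracy. This approach still needs $K$ to be compact and $M$ to be minimal everywhere.

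Theorem~\ref{t:main}~(i) removes both requirements. Essential finiteness implies holomorphic nondegeneracy, so Theorem~\ref{t:main} contains all of \cite[Theorem~1.2]{LMZ} and shows that one may take $k=0$ there. For strictly pseudoconvex hypersurfaces, results of the kind given in (ii) are due to Schoen \cite{Sc}. For parabolic geometries, which include Levi-nondegenerate hypersurfaces, they are due to Frances and Melnick \cite{FM}. Both papers work in the smooth category.

At minimal points, Theorem~\ref{t:stab} is a theorem of Juhlin and Lamel \cite{JL}, which extends \cite{LM}. Our contribution concerns the nonminimal points. For smooth CR manifolds, a stability group may embed in a Lie group without being one \cite{KZ}.

We also note that, under \eqref{e:F}, a theorem of Palais \cite{Pa} makes the subgroup generated by complete flows into a Lie group. Declaring this subgroup open gives $\Aut_\CR(M)$ a Lie topology, which could a priori be finer than every $\cC^r$ topology. The content of Theorem~\ref{t:main} is that it is the natural one.

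\begin{Exa}
The hypersurface $|z_1|^2+|z_2|^4-|z_3|^2=1$ in $\C^3$ is minimal and holomorphically nondegenerate, and finite nondegeneracy fails on its noncompact subset $\{z_2=0\}$. Both parts of Theorem~\ref{t:main} apply to it and to each of its connected open subsets. The hypersurface $\operatorname{Im}w=(\operatorname{Re}w)|z|^2$ in $\C^2$ is nonminimal along $\{w=0\}$, and part (i) applies to each of its connected open subsets.

On the other hand, $S^3\times\C$ is minimal but holomorphically degenerate, and $S^3\times\R$ is finitely nondegenerate but nowhere minimal. Both have infinite-dimensional automorphism groups.
\end{Exa}

We do not know whether the conclusion of (ii) persists in the presence of nonminimal points.

The proofs use a parametrization of automorphisms by flows. In Section~\ref{s:global} we show that such a parametrization at each point, with no uniformity in the point, makes $\Aut_\CR(M)$ a Lie group. In Section~\ref{s:param} we derive the parametrization from \eqref{e:F} by means of a doubling inequality in the complexification of $M$. Section~\ref{s:uniform} treats uniformly convergent sequences on minimal manifolds and relies on \cite{BMR,DJL,Tu}. The results above are deduced in Section~\ref{s:final}.

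\section{A sufficient condition for the automorphism group to be a Lie group}\label{s:global}

Let $m=\dim_\R M$. For $p\in M$, let $\cP_p$ be the set of germs $(M,p)\to M$ of real-analytic CR diffeomorphisms, with arbitrary target point. The germs with target in a given chart form a locally closed subset of $\cO^m$, where $\cO$ is the space of convergent power series in $m$ variables with its inductive limit topology. This defines the topology of $\cP_p$ and of $\Aut(M,p)\subset\cP_p$.

The space $\cO$ is a countable inductive limit of Banach spaces with compact inclusions. By \cite{Ko}, a sequence therefore converges if and only if its terms extend to a common complex neighbourhood and converge uniformly there, and every sequentially closed subset is closed. The second property passes to locally closed subspaces. Hence {\em openness and continuity in $\cP_p$ can be tested on sequences}. In particular, composition with a fixed CR diffeomorphism is continuous.

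We need two properties of the compact-open $\cC^\omega$ topology, both immediate from its definition:
\begin{enumerate}
\item[(a)] for each $p$, the map $\Aut_\CR(M)\to\cP_p$ sending $g$ to its germ $g_p$ is continuous;
\item[(b)] a real-analytic family of automorphisms depends continuously on its parameter.
\end{enumerate}

We write $\exp Y$ for the time-one map of a vector field $Y$. If $\fg$ is a finite-dimensional Lie algebra of real-analytic vector fields, Lie's theorem gives a local group law $*$ near $0\in\fg$ such that
\[
\exp Y\circ\exp Y'=\exp(Y*Y')
\]
on any given relatively compact set, for $Y,Y'$ small enough. If $\dim\hol(M,p)<\infty$, the map $\exp$ is continuous from a neighbourhood of $0\in\hol(M,p)$ to $\cP_p$. It is injective near $0$, because $Y\mapsto j^k_p\exp Y$ is an immersion at $0$ for large $k$.

\begin{Def}\label{d:exp}
We say that $M$ has the {\em exponential parametrization property at $p$} if $\dim\hol(M,p)<\infty$ and every sequence $g_\nu\to\id$ in $\cP_p$ satisfies $g_\nu=\exp Y_\nu$ for large $\nu$, with $Y_\nu\to0$ in $\hol(M,p)$.
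\end{Def}

\begin{Lem}\label{l:open}
Suppose that $M$ has the exponential parametrization property at $p$. Then $\exp$ maps every sufficiently small open neighbourhood $\mathcal N$ of $0\in\hol(M,p)$ homeomorphically onto an open subset of $\cP_p$. Moreover, $\Aut(M,p)$ is a Lie group with Lie algebra $\hol_0(M,p)$.
\end{Lem}

\begin{proof}
Let $Y\in\mathcal N$ and $g_\nu\to\exp Y$. Then $\exp(-Y)\circ g_\nu\to\id$, so for large $\nu$ we have $g_\nu=\exp(Y*Y_\nu)$ with $Y_\nu\to0$. Thus $\exp$ sends open subsets of $\mathcal N$ to open sets, which proves the first claim.

For small $Y$, Gronwall's inequality gives $|\exp Y(p)-p-Y(p)|\le C|Y|\,|Y(p)|$ in a chart. Hence $\exp Y$ fixes $p$ only if $Y(p)=0$. The local Lie group $\exp(\mathcal N\cap\hol_0(M,p))$ is therefore a neighbourhood of the identity in $\Aut(M,p)$. Translations are homeomorphisms and conjugations act linearly on $\hol_0(M,p)$, so the second claim follows.
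\end{proof}

\begin{Thm}\label{t:global}
Let $M$ be a connected real-analytic CR manifold with the exponential parametrization property at every point. Then the conclusions of Theorem~{\rm\ref{t:main}~(i)} hold. Furthermore, the compact-open $\cC^\omega$ topology is the coarsest topology for which all the maps $g\mapsto g_p\in\cP_p$, $p\in M$, are continuous.
\end{Thm}

\begin{proof}
Put $G=\Aut_\CR(M)$ and fix $p\in M$. For an open set $W$, let $\hol(W)$ be the algebra of real-analytic infinitesimal CR automorphisms of $W$. The algebra $\fg:=\hol(M)$ embeds in $\hol(M,p)$ and so is finite-dimensional. Fix a small ball around $0$ in $\fg$. Let $S$ be the set of those $Y$ in this ball for which $(\exp Y)_p$ is the germ of an element $g_Y\in G$. Note that $g_Y=\exp Y$ on every connected open neighbourhood of $p$ on which $\exp Y$ is defined.

\smallskip
{\bf Step 1.} {\em For every $\eps>0$ there are points $p_1,\dots,p_s\in M$ and open neighbourhoods $\mathcal U_i$ of $\id$ in $\cP_{p_i}$ such that}
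\begin{equation}\label{e:nbhd}
\{g\in G: g_{p_i}\in\mathcal U_i,\ 1\le i\le s\}\subset\{g_Y:Y\in S,\ |Y|<\eps\}.
\end{equation}

Exhaust $M$ by connected relatively compact open sets $W_j\ni p$. The images of $\hol(W_j)$ in $\hol(M,p)$ decrease and hence stabilize. For $W=W_j$ with $j$ large, every element of $\hol(W)$ therefore extends to $M$.

Cover $\overline W$ by strongly convex balls $V_1,\dots,V_s$ of some Riemannian metric, with centres $p_1=p,p_2,\dots,p_s$. Take them so small that all elements of $\hol(M,p_i)$ are defined near $\overline{V_i}$. Each nonempty intersection $V_i\cap V_j$ is connected, and we choose a point $x_{ij}$ in it. Choose neighbourhoods $\mathcal N_i$ of $0\in\hol(M,p_i)$ so small that, for $Y\in\mathcal N_i$, the map $\exp Y$ is defined on $V_i$, and the germ of $Y$ at each $x_{ij}$ lies in a fixed neighbourhood of $0\in\hol(M,x_{ij})$ on which $\exp$ is injective. By Lemma~\ref{l:open} we may take $\mathcal U_i=\exp\mathcal N_i$.

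If $g$ belongs to the left side of \eqref{e:nbhd}, then $g=\exp Y_i$ on $V_i$ with $Y_i\in\mathcal N_i$. Thus $Y_i=Y_j$ near $x_{ij}$, and hence on $V_i\cap V_j$. The $Y_i$ glue to an element of $\hol(W)$, which extends to some $Y\in\fg$. If $\mathcal N_1$ is small, then $|Y|<\eps$ and $g=g_Y$.

\smallskip
{\bf Step 2.} For small $Y,Y'\in S$ we have $-Y\in S$ and $Y*Y'\in S$, the corresponding automorphisms being $g_Y^{-1}$ and $g_Y\circ g_{Y'}$. Hence $\overline S$ is a closed local subgroup of $(\fg,*)$. By the local form of the closed subgroup theorem \cite[Ch.~III, \S8.2]{Bo}, $\overline S$ coincides near $0$ with a subalgebra $\fh\subset\fg$. We claim that {\em every $X\in\fh$ is complete}.

Fix $X\in\fh$ and $x\in M$, and choose a connected relatively compact open set $W'$ containing $p$ and $x$. For small $Y\in\fg$, push-forward by $\exp Y$ defines a linear automorphism $A_Y=e^{-\operatorname{ad}Y}$ of $\fg$, and $A_{Y*Y'}=A_YA_{Y'}$. If also $Y\in S$, then $g_Y=\exp Y$ on $W'$, so $(g_Y)_*=A_Y$ on $\fg$ by analyticity.

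For small $Y\in\fh$, let $T(Y)\in(0,\infty]$ be the maximal forward existence time in $M$ of the integral curve of $A_YX$ starting at $\exp Y(x)$. Choose $\eta>0$ small, and then $t_0>0$ with $|t_0X|\le\eta$. If $|Y|\le\eta$, this integral curve is $t\mapsto\exp Y(\exp tX(x))$ for $0\le t\le t_0$. Since $A_{Y*t_0X}X=A_YX$, we obtain
\[
T(Y)=t_0+T(Y*t_0X).
\]
As $S$ is dense in $\fh$ near $0$, we can write $Y*t_0X=Y''*Y'$ with $Y''\in S$, $Y'\in\fh$ and $|Y'|\le\eta$. The global diffeomorphism $g_{Y''}$ sends $\exp Y'(x)$ to $\exp(Y''*Y')(x)$, and it sends $A_{Y'}X$ to $A_{Y''*Y'}X$. Hence $T(Y''*Y')=T(Y')$.

So for every $Y\in\fh$ with $|Y|\le\eta$ there is another such element $Y'$ with $T(Y)=t_0+T(Y')$. Iterating gives $T(0)=\infty$. The same argument applies to $-X$, and the claim follows.

\smallskip
{\bf Step 3.} By Step 2, $S$ coincides with $\fh$ near $0$. Conversely, if $X\in\fg$ is complete, then $tX\in S$ for small $t$, so $X\in\fh$. Thus $\fh$ is the set of complete elements of $\fg$, and it is invariant under $G$. It follows that $G$ has a Lie group structure with charts $X\mapsto g_0\circ\exp X$, where $g_0\in G$ and $X\in\fh$ is small (compare \cite{Pa}). In these charts the action on $M$ is real-analytic.

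By (b), the Lie topology is at least as fine as the $\cC^\omega$ topology. By (a), the latter is at least as fine as the topology generated by the germ maps. By \eqref{e:nbhd} and its left translates, this last topology is at least as fine as the Lie topology. All three therefore coincide.
\end{proof}

\section{Exponential parametrization of local CR diffeomorphisms}\label{s:param}

The second ingredient of Theorem~\ref{t:main}~(i) is the following local result.

\begin{Thm}\label{t:param}
A real-analytic CR manifold satisfying \eqref{e:F} has the exponential parametrization property at every point.
\end{Thm}

\subsection{The linearized equations}

Fix $p\in M$ and real-analytic coordinates $x\in\R^m$ centred at $p$. Let $(L_b)$ be a real-analytic frame of $T^{0,1}M$ near $0$, and let $(\theta^a)$ be a frame of its annihilator. A local diffeomorphism $x\mapsto x+u(x)$ is CR if and only if
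\[
\theta^a(x+u(x))\,(I+Du(x))\,L_b(x)=0\quad\text{for all }a,b.
\]
We add the same equations with $\bar\theta^a,\bar L_b$ in place of $\theta^a,L_b$, and extend all coefficients holomorphically. The result is a system
\begin{equation}\label{e:nonlin}
F(x,u,Du)=0,
\end{equation}
where $F$ is holomorphic near the origin and $F(x,0,0)\equiv0$.

Let $P$ be the linearization of \eqref{e:nonlin} at $u=0$. For $x\in\C^m$ near $0$, let $\cS_x$ be the space of germs at $x$ of holomorphic solutions of $Pu=0$. These are the holomorphic vector fields preserving the two distributions obtained by complexifying $T^{0,1}M$ and $T^{1,0}M$. For real $x$ we have $\cS_x=\hol(M,x)\otimes\C$.

\begin{Lem}\label{l:janet}
Assume \eqref{e:F}. There are a connected neighbourhood $\Omega$ of $0\in\C^m$, a holomorphic function $\delta\not\equiv0$ on $\Omega$, and a finite list $Ju$ of partial derivatives of the components of $u$, with the following properties.
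\begin{enumerate}
\item[(i)] There are matrices $A_j$ and linear differential operators $B_j$, $0\le j\le m$, with holomorphic coefficients on $\Omega$, such that every holomorphic $u$ satisfies
\begin{align}
\delta\,u&=A_0Ju+B_0Pu,\label{e:J0}\\
\delta\,\partial_j(Ju)&=A_jJu+B_jPu,\qquad 1\le j\le m.\label{e:J1}
\end{align}
\item[(ii)] The spaces $\cS_x$ form a locally constant sheaf of finite rank on $\Omega\setminus\{\delta=0\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use the Riquier--Janet theory of linear systems \cite{Ri,Ja}. Let $\mathbb K$ be the field of meromorphic germs at $0$, and let $\mathcal D$ be the ring of linear differential operators over $\mathbb K$. Let $\mathcal Q$ be the quotient of $\mathcal D^m$ by the left submodule generated by the rows of $P$.

Rank the derivatives of $u$ first by order and then lexicographically. Janet's algorithm produces a finite passive orthonomic system generating the same submodule, and its parametric derivatives form a $\mathbb K$-basis of $\mathcal Q$. Only finitely many elements of $\mathbb K$ occur in this system, in its passivity identities, and in the relations expressing each of the two systems through the other. Let $\delta$ be a common denominator.

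At a point $x$ near $0$ with $\delta(x)\ne0$, Riquier's theorem applies. It says that a holomorphic solution is determined by the values of its parametric derivatives at $x$, and that any choice of values with finitely many nonzero entries is attained. Hence $\dim\cS_x=\dim_{\mathbb K}\mathcal Q$ as elements of $\N\cup\{\infty\}$. Taking $x$ real, we see from \eqref{e:F} that this number is finite.

Independent solutions remain independent at nearby points, so (ii) follows from the constancy of the dimension. For (i), let $Ju$ be the list of parametric derivatives, which may be empty. Expand the classes of $u$ and $\partial_j(Ju)$ in this basis of $\mathcal Q$, and multiply $\delta$ by the new denominators.
\end{proof}

\subsection{A doubling inequality}

The system \eqref{e:J1} may have irregular singularities along $\{\delta=0\}$. We shall integrate it only near a torus that avoids this set, and let the maximum principle control the interior.

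After a real linear change of coordinates, $\delta(0,\dots,0,x_m)\not\equiv0$. There are then arbitrarily small polydiscs $\Delta$ centred at $0$ such that $\delta$ has no zero on the distinguished boundary $\mathbb T$ of $\Delta$: choose the last radius first, and then take the others small. Given such a $\Delta$, choose $\lambda>1$ so close to $1$ that $\lambda^4\overline\Delta\subset\Omega$ and that $\delta\neq0$ on $t\mathbb T$ for $1\le t\le\lambda^2$. Put
\[
\|u\|_j:=\max_i\ \sup_{\lambda^j\Delta}|u_i|,\qquad 0\le j\le4.
\]

\begin{Pro}\label{p:doubling}
There are $\eps,C>0$ such that every solution $u$ of \eqref{e:nonlin} that is holomorphic near $\lambda^4\overline\Delta$ and has $\|u\|_4\le\eps$ satisfies
\[
\|Pu\|_0\le C\|u\|_1^2,\qquad \|u\|_2\le C\|u\|_1.
\]
\end{Pro}

\begin{proof}
Taylor's formula and \eqref{e:nonlin} give $|Pu|\le C(|u|+|Du|)^2$ wherever $u$ and $Du$ are small. By Cauchy's estimates, this implies the first inequality, and also
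\[
\|B_jPu\|_2\le C\|u\|_3^2,\qquad 0\le j\le m.
\]
For $x\in\mathbb T$ and $1\le t\le\lambda^2$, put $y(t)=(Ju)(tx)$. Cauchy's estimates and \eqref{e:J1} give
\[
|y(1)|\le C\|u\|_1,\qquad |y'(t)|\le C|y(t)|+C\|u\|_3^2.
\]
By Gronwall's inequality and \eqref{e:J0}, we have $|u|\le C\|u\|_1+C\|u\|_3^2$ on $\lambda^2\mathbb T$. The maximum principle gives the same bound for $\|u\|_2$.

Hadamard's three circles theorem, applied to $t\mapsto u_i(tx)$ for $x\in\overline\Delta$, yields $\|u\|_3^2\le\|u\|_2\|u\|_4$. Therefore
\[
\|u\|_2\le C\|u\|_1+C\eps\|u\|_2.
\]
The last term can be absorbed when $\eps$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{t:param}}

We use the classical device of rescaling maps close to the identity so as to obtain a vector field \cite{Ca,BM}. Proposition~\ref{p:doubling} ensures that the limit is not zero.

Choose $k$ such that $j^k_0$ is injective on $\hol(M,p)$, and let $\sigma$ be a linear left inverse of this injection. For $Y\in\hol(M,p)$ near $0$ and a $k$-jet $\Lambda$ near $j^k_0\id$, consider
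\[
\sigma\big(j^k_0(\exp(-Y)\circ\Lambda-\id)\big)\in\hol(M,p).
\]
This is a smooth function of $(Y,\Lambda)$. It vanishes at $(0,j_0^k\id)$, where its derivative in $Y$ is minus the identity.

Let $g_\nu\to\id$ in $\cP_p$. For large $\nu$, the implicit function theorem gives $Y_\nu\to0$ such that
\[
u_\nu:=\exp(-Y_\nu)\circ g_\nu-\id\quad\text{satisfies}\quad\sigma(j^k_0u_\nu)=0.
\]
The $u_\nu$ solve \eqref{e:nonlin}, are real at real points, and tend to $0$ uniformly on a fixed complex neighbourhood of $0$. Choose $\Delta$ and $\lambda$ as above with $\lambda^4\overline\Delta$ inside this neighbourhood.

Suppose that $u_\nu\not\equiv0$ along a subsequence. By Proposition~\ref{p:doubling}, the maps $v_\nu=u_\nu/\|u_\nu\|_1$ are uniformly bounded on $\lambda^2\Delta$, and $\|Pv_\nu\|_0\to0$. By Montel's theorem, a further subsequence converges uniformly on $\lambda\overline\Delta$ to a holomorphic map $v$ with $\|v\|_1=1$. The limit is real at real points and satisfies $Pv=0$, so $v\in\hol(M,p)$. But then $v=\sigma(j^k_0v)=0$, a contradiction. Hence $g_\nu=\exp Y_\nu$ for all large $\nu$. \qed

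\section{Uniformly convergent sequences of local CR diffeomorphisms}\label{s:uniform}

Throughout this section, $M$ is holomorphically nondegenerate and minimal at every point. Thus \eqref{e:F} holds, and Theorem~\ref{t:param} and Lemma~\ref{l:open} apply.

We say that a sequence $g_\nu\in\cP_p$ {\em converges in $\cC^0$} if its terms are represented, on one neighbourhood of $p$ in $M$, by real-analytic local CR diffeomorphisms that converge uniformly. No common complex neighbourhood is required. This property is preserved under composition with germs that converge on a common complex neighbourhood to a CR diffeomorphism, and with their inverses.

\begin{Thm}\label{t:uniform}
Let $p\in M$ and $g_\nu\in\cP_p$. If $g_\nu\to\id$ in $\cC^0$, then $g_\nu\to\id$ in $\cP_p$.
\end{Thm}

It suffices to show that every subsequence has a further subsequence converging to $\id$, so we pass to subsequences freely. The statement is local, and we may assume that $M$ is a connected generic submanifold of $\C^N$. Elements of $\cP_p$ and of $\hol(M,p)$ then extend uniquely to germs of biholomorphisms and of holomorphic vector fields in $\C^N$. Convergence in $\cP_p$ is equivalent to uniform convergence of these extensions on a common neighbourhood of $p$.

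We use three known results, valid at every $p\in M$.
\begin{enumerate}
\item[(R1)] (Baouendi, Mir and Rothschild \cite{BMR}.) Every invertible formal holomorphic map sending $(M,p)$ into itself converges. For large $l$, the only such map with the $l$-jet of the identity is the identity.
\item[(R2)] (Della Sala, Juhlin and Lamel \cite{DJL}.) The equivalence locus $E_p=\{g(p):g\in\cP_p\}$ is a locally closed submanifold of $M$.
\item[(R3)] (Tumanov \cite{Tu}; see also \cite{BERbook}.) For every neighbourhood $V$ of $p$ in $M$ there is a connected open wedge $\mathcal W$ with edge $M$ at $p$ such that every continuous CR function $f$ on $V$ has a holomorphic extension $\hat f$ to $\mathcal W$, continuous up to the edge.
\end{enumerate}
In (R3), the extension is unique by boundary uniqueness. It satisfies $\sup_{\mathcal W}|\hat f|\le\sup_V|f|$, since $1/(f-c)$ also extends whenever $|c|>\sup_V|f|$.

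\subsection{Stability groups and equivalence loci}

Fix a ball $B_0\subset\C^N$ centred at $p$ such that $M\cap\overline{B_0}$ is compact. For large $k$, let $\mathcal F_k$ be the set of holomorphic maps $H\colon\{|Z-p|<1/k\}\to\overline{B_0}$ that send $M$ into $M$ and satisfy $|\det H'(p)|\ge1/k$. By Montel's theorem, $\mathcal F_k$ is a compact and sequentially compact subset of $\cP_p$. Every element of $\cP_p$ with target in $B_0$ lies in some $\mathcal F_k$.

The next lemma is a Baire category argument of the kind used by Effros \cite{Ef}.

\begin{Lem}\label{l:base}
If $q_\nu\in E_p$ and $q_\nu\to p$, then along a subsequence there are $K_\nu\to\id$ in $\cP_p$ with $K_\nu(p)=q_\nu$. Consequently, it suffices to prove Theorem~{\rm\ref{t:uniform}} at $p$ for sequences in $\Aut(M,p)$.
\end{Lem}

\begin{proof}
By (R2), $E_p\cap B_0$ is a Baire space. Hence one of the compact sets $\{H(p):H\in\mathcal F_k\}$ contains a neighbourhood in $E_p$ of some point $H_*(p)$, with $H_*\in\cP_p$. For large $\nu$ we can then write $H_*(q_\nu)=F_\nu(p)$ with $F_\nu\in\mathcal F_k$. Along a subsequence, $F_\nu\to F_\infty$, where $F_\infty(p)=H_*(p)$. Take
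\[
K_\nu=H_*^{-1}\circ F_\nu\circ F_\infty^{-1}\circ H_*.
\]
For the last assertion, put $q_\nu=g_\nu(p)$ and replace $g_\nu$ by $K_\nu^{-1}\circ g_\nu$.
\end{proof}

Let $G^l$ be the real algebraic group of $l$-jets of biholomorphisms of $(\C^N,p)$. Recall that a semialgebraic subgroup of $G^l$ is closed and has finitely many components. Recall also that a decreasing sequence of closed subgroups of a Lie group, each with finitely many components, is eventually constant. Part (i) below is essentially contained in \cite{JL}; we include a proof of the form we need.

\begin{Lem}\label{l:orbit}
The following holds for all large $l$.
\begin{enumerate}
\item[(i)] The map $j^l_p$ is a Lie group isomorphism of $\Aut(M,p)$ onto a semialgebraic subgroup of $G^l$.
\item[(ii)] Let $G^l$ act on the right on a finite-dimensional real vector space by a rational representation, and let $e$ be a vector. Then the stabilizer $\Gamma$ of $e$ in $\Aut(M,p)$ has finitely many components. If $H_\nu\in\Aut(M,p)$ and $e\cdot j^l_pH_\nu\to e$, then $H_\nu=S_\nu\circ K_\nu$ with $S_\nu\in\Gamma$ and $K_\nu\to\id$ in $\Aut(M,p)$.
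\end{enumerate}
\end{Lem}

\begin{proof}
(i) The $k$-jets that preserve the ideal of $M$ modulo terms of order $k+1$ form a real algebraic subgroup of $G^k$. For fixed $l$, the images of these groups in $G^l$ are semialgebraic and decrease with $k$. They therefore stabilize at a semialgebraic group $A^l$. The projections $A^{l+1}\to A^l$ are onto, so $A^l$ is the set of $l$-jets of formal automorphisms of $(M,p)$.

By (R1), $j^l_p\colon\Aut(M,p)\to A^l$ is a continuous bijective homomorphism for large $l$. Its source is a Lie group by Lemma~\ref{l:open}, and it is $\sigma$-compact because it is closed in $\cP_p$ and covered by the $\mathcal F_k$. The open mapping theorem gives (i).

(ii) The stabilizer and the orbit of $e$ under $A^l$ are semialgebraic. A nonempty semialgebraic set is locally closed near one of its points, so the orbit is locally closed by homogeneity. The orbit map is then open onto the orbit, by Baire's theorem. Thus there are $K_\nu\to\id$ with $e\cdot j^l_pK_\nu=e\cdot j^l_pH_\nu$, and we put $S_\nu=H_\nu\circ K_\nu^{-1}$.
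\end{proof}

\subsection{Regular points}

We call $q\in M$ {\em regular} if the dimensions of $\hol(M,x)$ and of $\{Y(x):Y\in\hol(M,x)\}$ are constant for $x$ near $q$. The first dimension is locally constant on a dense open set, by Lemma~\ref{l:janet}. The second is bounded and lower semicontinuous. Hence the regular points form a dense open set.

\begin{Pro}\label{p:regular}
Theorem~{\rm\ref{t:uniform}} holds at every regular point $q$.
\end{Pro}

\begin{proof}
By Lemma~\ref{l:base}, we consider $H_\nu\in\Aut(M,q)$ with $H_\nu\to\id$ in $\cC^0$. Put $\fg=\hol(M,q)$, and regard its elements as holomorphic vector fields on a fixed ball $B\ni q$.

\smallskip
{\bf Step 1.} By (R3), the representatives of $H_\nu$ on $M$ extend to maps $\hat H_\nu$ on a fixed wedge $\mathcal W\Subset B$, and $\hat H_\nu\to\id$ uniformly on $\mathcal W$. For $X\in\fg$, the pull-back $H_\nu^*X$ lies in $\fg$ and satisfies
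\[
H_\nu'\cdot H_\nu^*X=X\circ H_\nu
\]
near $q$. By boundary uniqueness and analytic continuation, the same identity holds on $\mathcal W$ for large $\nu$, with $\hat H_\nu'$ and $X\circ\hat H_\nu$ in place of $H_\nu'$ and $X\circ H_\nu$. Hence $H_\nu^*X\to X$ on a closed ball contained in $\mathcal W$, and so in the finite-dimensional space $\fg$.

Take $l$ so large that $j_q^{l-1}$ is injective on $\fg$. Apply Lemma~\ref{l:orbit}~(ii) to the tuple $e$ of $(l-1)$-jets of a basis of $\fg$, with $G^l$ acting by pull-back. This reduces us to the case
\[
H_\nu\in\Gamma:=\{H\in\Aut(M,q):H^*X=X\text{ for all }X\in\fg\}.
\]
The group $\Gamma$ has finitely many components. Its Lie algebra $\mathfrak z$ consists of the central elements of $\fg$ that vanish at $q$. It is abelian, so the identity component of $\Gamma$ is $\exp\mathfrak z$. Along a subsequence, $H_\nu=c\circ\exp Y_\nu$ with $c\in\Gamma$ fixed and $Y_\nu\in\mathfrak z$. The germs $\exp Y_\nu$ thus have representatives $f_\nu$ that converge uniformly to $c^{-1}$ on a neighbourhood of $q$ in $M$.

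\smallskip
{\bf Step 2.} We show that $(Y_\nu)$ is bounded. Use real coordinates $x$ on $M$ centred at $q$. Since $q$ is regular, there are $X_1,\dots,X_s\in\fg$ whose values form a basis of $\{X(x):X\in\fg\}$ at each point of a ball $\{|x|\le\rho\}$.

For $Y\in\mathfrak z$, write $Y(x)=\sum a_j(x)X_j(x)$, so that $|a_j(x)|\le C|Y(x)|$. Since $[Y,X_j]=0$, we have $DY\cdot X_j=DX_j\cdot Y$. Therefore
\[
|DY\cdot Y|=\Big|\sum a_j\,DX_j\cdot Y\Big|\le C|Y|^2
\]
pointwise on the ball, with $C$ independent of $Y$. So every integral curve $\gamma$ of $Y$ in the ball satisfies $|\gamma''|\le C|\gamma'|^2$.

Fix $\eta>0$ with $\eta<\rho/4$ and $4C\eta\le1$. If $|x|\le\rho/2$ and $|Y(x)|\le\eta$, the integral curve from $x$ exists up to time one and has speed at most $2\eta$. Hence
\begin{equation}\label{e:displ}
|\exp Y(x)-x-Y(x)|\le2C\eta^2\le\eta/2.
\end{equation}

Suppose that $Y_\nu\to\infty$ along a subsequence. The supremum over any small ball around $0$ is a norm on $\fg$, and $Y_\nu(0)=0$. So for large $\nu$ there is a point $x_\nu$ of least norm with $|Y_\nu(x_\nu)|=\eta$, and $x_\nu\to0$. The map $\exp Y_\nu$ is defined and real-analytic on $\{|x|\le|x_\nu|\}$, so it equals $f_\nu$ there. Now \eqref{e:displ} gives $|f_\nu(x_\nu)-x_\nu|\ge\eta/2$. This contradicts $f_\nu(x_\nu)\to c^{-1}(0)=0$.

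Thus a subsequence of $(Y_\nu)$ converges, and the corresponding $H_\nu$ converge in $\Aut(M,q)$. Their limit is their $\cC^0$ limit, which is $\id$.
\end{proof}

\subsection{Reflection identities and Lie series}

To pass from regular points to an arbitrary point $p=0$, we use an infinitesimal form of the reflection function technique (compare \cite{BMR,JL}).

Let $n$ and $d$ be the CR dimension and the codimension of $M$. In suitable linear coordinates, the complexification of $M$ is
\[
\cM=\{(Z,\zeta)\in\C^N\times\C^N:\tau=R(Z,\chi)\},\qquad\zeta=(\chi,\tau)\in\C^n\times\C^d,
\]
with $R$ holomorphic near $0$. We use $(Z,\chi)$ as coordinates on $\cM$. A complexified chart of $M$ identifies $(\cM,0)$ with the space $(\C^m,0)$ of Section~\ref{s:param}. We take the set $\Omega$ of Lemma~\ref{l:janet} to be a small product of polydiscs $B\times B'$ in the coordinates $(Z,\chi)$, and put $D=\{\delta=0\}\subset\Omega$.

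The complexifications of $T^{0,1}M$ and $T^{1,0}M$ are tangent to the foliations $\{Z=\mathrm{const}\}$ and $\{\zeta=\mathrm{const}\}$ of $\cM$. By minimality, the vector fields tangent to these foliations and their iterated brackets span $T\cM$ on $\Omega$, if $\Omega$ is small. Consequently:
\begin{equation}\label{e:min}
\text{no germ of a complex hypersurface in $\Omega$ is tangent to both foliations.}
\end{equation}

By holomorphic nondegeneracy, there are indices $i_j$ and multiindices $\alpha_j$ such that the map
\[
\Phi(Z):=\big(\partial_\chi^{\alpha_j}R_{i_j}(Z,0)\big)_{1\le j\le N}
\]
has generic rank $N$. Indeed, otherwise Cramer's rule would give a nonzero holomorphic vector field in $Z$ that annihilates $R$, and hence is tangent to $M$.

For a local solution $\xi$ of $P\xi=0$, viewed as a vector field on $\cM$, put $X=\xi Z$ and $X'=(X'_1,X'_2)=(\xi\chi,\xi\tau)$. Since $\xi$ preserves both foliations, $X$ is locally a function of $Z$ alone and $X'$ is locally a function of $\zeta$ alone. Applying $\xi$ to the equation of $\cM$ gives
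\begin{equation}\label{e:reflect}
R_Z\,X=X'_2-R_\chi X'_1.
\end{equation}

\begin{Lem}\label{l:mero}
After shrinking $\Omega$, there is a finite-dimensional space $\fm$ of meromorphic vector fields on $\Omega$ that restricts isomorphically onto $\cS_x$ for each $x\in\Omega\setminus D$. Moreover, there are holomorphic functions $a(Z)\not\equiv0$ and $b(\zeta)\not\equiv0$ such that, for all $\xi\in\fm$, the product $aX$ is a holomorphic function of $Z$ and $bX'$ is a holomorphic function of $\zeta$.
\end{Lem}

\begin{proof}
Let $D'\subset D$ consist of the singular points of $D$ and of the smooth points at which both foliations are tangent to $D$. It is an analytic set, cut out by a reduced equation of $D$ and its derivatives along the foliations. By \eqref{e:min}, it has codimension at least two in $\Omega$.

Let $x_0\in D\setminus D'$, and suppose first that the foliation $\{\zeta=\mathrm{const}\}$ is transversal to $D$ at $x_0$. Choose a coordinate polydisc $U$ around $x_0$, with coordinates $(t,y)$, such that $D\cap U=\{t=0\}$ and $\partial_t$ is tangent to this foliation. By Lemma~\ref{l:janet}~(ii), every solution germ $\xi$ at a point of $U\setminus D$ continues to the universal cover of $U\setminus D$. There $X'$ is independent of $t$. It is therefore single-valued and extends holomorphically to $U$.

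Apply $\partial_\chi^{\alpha_j}$ to the $i_j$-th component of \eqref{e:reflect}, and use $\partial_\chi X=0$. Cramer's rule shows that $\mu X$ is also single-valued and holomorphic on $U$, where
\[
\mu:=\det\big(\partial_Z\partial_\chi^{\alpha_j}R_{i_j}\big)_{1\le j\le N}\not\equiv0.
\]
If instead the other foliation is transversal to $D$ at $x_0$, we exchange the roles of $Z$ and $\zeta$, and obtain a function $\mu'\not\equiv0$ in place of $\mu$. In both cases $\xi$ is single-valued on $U\setminus D$, and $\mu\mu'\xi$ extends holomorphically to $U$.

The locally constant sheaf of solutions thus extends to a locally constant sheaf on $\Omega\setminus D'$. This set is simply connected, so every solution germ continues to a single-valued solution $\xi$ on $\Omega\setminus D$. The field $\mu\mu'\xi$ is holomorphic on $\Omega\setminus D'$, and hence on $\Omega$. This proves the first assertion.

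The meromorphic map $X$ is independent of $\chi$, so we can take $a(Z)=(\mu\mu')(Z,\chi_0)$ for a generic $\chi_0$. The function $b$ is obtained symmetrically, after shrinking $\Omega$.
\end{proof}

For $\xi\in\fm$, we now regard $X$ as the meromorphic vector field $\sum X_j(Z)\,\partial/\partial Z_j$ on $B$. Although $X$ may have poles, the next lemma shows that its iterates applied to $\Phi$ do not.

\begin{Lem}\label{l:lie}
There is a neighbourhood $\Delta$ of $0\in\C^N$ such that, for all small $\xi\in\fm$, the series
\[
\Phi_\xi:=\sum_{k\ge0}\frac{X^k\Phi}{k!}
\]
has holomorphic terms and converges uniformly on $\Delta$. Moreover, $\Phi_\xi\to\Phi$ uniformly on $\Delta$ as $\xi\to0$.
\end{Lem}

\begin{proof}
Let $X$ act on functions of $(Z,\chi)$ through the variable $Z$, so that it commutes with $\partial_\chi$. Equation \eqref{e:reflect} reads
\[
XR=X'_2(\chi,R)-R_\chi X'_1(\chi,R).
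\]
By induction and the chain rule, $X^kR$ is a polynomial in the $\chi$-derivatives of $R$. Its coefficients have the form $c(\chi,R)$, where $c(\zeta)$ is a holomorphic function divided by a power of $b(\zeta)$. The polar set of $X^kR$ thus lies in $\{b(\zeta)=0\}$, and it clearly lies in $\{a(Z)=0\}$ as well.

A hypersurface contained in both sets would be tangent to both foliations at its generic points, contrary to \eqref{e:min}. Hence $X^kR$ is holomorphic on $\Omega$, and so $X^k\Phi$ is holomorphic on $B$.

As in Section~\ref{s:param}, choose a polydisc $\Delta\Subset B$ centred at $0$, in suitable linear coordinates, such that $a\ne0$ on its distinguished boundary $\mathbb T$. There is $\eps>0$ such that, for $|\xi|\le\eps$, the flow of $X$ starting on $\mathbb T$ exists for complex times $|t|\le1$ and stays in a fixed compact subset of $B\setminus\{a=0\}$. Cauchy's estimates in $t$ and homogeneity in $\xi$ give
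\[
|X^k\Phi|/k!\le C\,(|\xi|/\eps)^k
\]
on $\mathbb T$, for all $\xi\in\fm$ and all $k$. By the maximum principle the same bound holds on $\Delta$, and the lemma follows.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{t:uniform}}

By Lemma~\ref{l:base}, we consider $H_\nu\in\Aut(M,0)$ whose representatives $g_\nu$ converge uniformly to $\id$ on a connected neighbourhood $V\Subset\Delta$ of $0$ in $M$. Choose a regular point $q\in V$ with $(q,\bar q)\in\Omega\setminus D$.

By Proposition~\ref{p:regular} and Theorem~\ref{t:param}, for large $\nu$ we have $g_\nu=\exp Y_\nu$ near $q$, with $Y_\nu\to0$ in $\hol(M,q)$. By Lemma~\ref{l:mero}, $Y_\nu$ is the germ of some $\xi_\nu\in\fm$, and $\xi_\nu\to0$. Expanding the flow in its Lie series gives $\Phi\circ g_\nu=\Phi_{\xi_\nu}$ near $q$ in $M$. Both sides are real-analytic on $V$, so they agree on $V$. Since $M$ is generic, $\Phi\circ H_\nu=\Phi_{\xi_\nu}$ as germs at $0\in\C^N$. Lemma~\ref{l:lie} now gives
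\begin{equation}\label{e:jets}
j^l_0(\Phi\circ H_\nu)\longrightarrow j^l_0\Phi\quad\text{for every }l.
\end{equation}

Let $\Gamma_l$ be the stabilizer of $j^l_0\Phi$ in $\Aut(M,0)$, acting by right composition. By Lemma~\ref{l:orbit}, for large $l$ these are closed subgroups with finitely many components, and they decrease with $l$. So for large $l$ they equal
\[
\Gamma=\{H\in\Aut(M,0):\Phi\circ H=\Phi\}.
\]
A vector field in the Lie algebra of $\Gamma$ annihilates $\Phi$, and so vanishes because $\Phi$ has generic rank $N$. Hence $\Gamma$ is finite.

By \eqref{e:jets} and Lemma~\ref{l:orbit}~(ii), $H_\nu=S_\nu\circ K_\nu$ with $S_\nu\in\Gamma$ and $K_\nu\to\id$. Along a subsequence $S_\nu$ is constant, and then $H_\nu$ converges in $\Aut(M,0)$. Its limit is its $\cC^0$ limit, which is $\id$. \qed

\section{Proofs of the main results}\label{s:final}

\begin{proof}[Proof of Theorem~{\rm\ref{t:main}}]
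The automorphisms that preserve each component of $M$ form a normal subgroup of finite index. It is open in each of the topologies considered, and it is the product of the automorphism groups of the components. We may therefore assume that $M$ is connected. Part (i) then follows from Theorems~\ref{t:param} and~\ref{t:global}.

For (ii), note that every $\cC^r$ topology lies between the $\cC^0$ and $\cC^\omega$ topologies, and that the $\cC^0$ topology is a metrizable group topology. It thus suffices to consider a sequence $g_\nu\to\id$ in the compact-open $\cC^0$ topology. By Theorem~\ref{t:uniform}, $(g_\nu)_p\to\id$ in $\cP_p$ for every $p\in M$. By the last assertion of Theorem~\ref{t:global}, $g_\nu\to\id$ in the $\cC^\omega$ topology. Hence all the topologies coincide.

In particular, $\Aut_\CR(M)$ is a locally compact subgroup of the Hausdorff topological group of homeomorphisms of $M$. Every such subgroup is closed.
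\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:stab}}]
Combine Theorem~\ref{t:param} with Lemma~\ref{l:open}.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:hyp}}]
A nowhere minimal real-analytic hypersurface is Levi-flat, and hence holomorphically degenerate when the ambient dimension is at least two. So $M$ is minimal at some point, and Theorem~\ref{t:main}~(i) applies. In a complex surface, a connected real-analytic hypersurface that is not Levi-flat has a Levi-nondegenerate point, and is therefore holomorphically nondegenerate \cite[Proposition~1.1.1]{BER98}.
\end{proof}

\end{document}
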